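\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathsf T}
\newcommand{\ee}{\mathbf e}
\newcommand{\PGL}{\mathrm{PGL}_2(\CC)}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{The topological type of a line arrangement is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two complex line arrangements have the same topological type, or whether their complements have isomorphic fundamental groups. This already holds for pairs of arrangements conjugate under a fixed involution of a fixed number field. Hence no computable invariant detects all arithmetic Zariski pairs. The proof rests on an exact topological classification of a family of arrangements built from configurations of points on a line.
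\end{abstract}

\maketitle

\section{Introduction}

The \emph{topological type} of a plane curve $C$ is the homeomorphism type of $(\CC\PP^2,C)$. Zariski~\cite{Zar} discovered that it is not determined by the combinatorics of $C$, and two curves which witness this are called a \emph{Zariski pair}~\cite{Art}. The first pairs of line arrangements are due to Rybnikov~\cite{Ryb} and to Artal, Carmona, Cogolludo and Marco~\cite{ACCM}. A pair is \emph{arithmetic} if its members are Galois conjugate. Guerville-Ball\'e~\cite{Gue16} found arithmetic pairs of twelve lines by means of the linking invariant of~\cite{AFG}, and stressed how little is understood about what characterizes the topological type of an arrangement. The groups of his examples were separated in~\cite{ACGM}, and further invariants have followed~\cite{Gue22,Rod,Suc}.

Much can be computed from the equations of an arrangement $\A$. This includes its braid monodromy~\cite{Gue26} and a presentation of the group $\pi_1(E_\A)$ of the complement $E_\A$. It also includes the connected components of the realization space, on each of which the topological type is constant~\cite{Ran}. One could therefore hope that a fine enough computable invariant settles every case. We show that this is impossible.

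\begin{thm}\label{main}
There are a number field $K\subset\CC$ of degree $32$, an involution $\sigma$ of $K$, and an algorithm which turns any two-counter machine $\T$ into a line arrangement $\A_\T$ defined over $K$, with the following properties.
\begin{enumerate}
\item If $\T$ halts when started with empty counters, then $\A_\T$ and its conjugate $\A_\T^\sigma$ are ambient isotopic in $\CC\PP^2$.
\item Otherwise, $\pi_1(E_{\A_\T})$ and $\pi_1(E_{\A_\T^\sigma})$ are not isomorphic.
\end{enumerate}
\end{thm}

The halting problem for these machines is undecidable~\cite[Ch.~14]{Min}. So no algorithm decides whether two conjugate arrangements over $K$ form a Zariski pair. The same holds for deciding whether their complements are homeomorphic, are homotopy equivalent, or have isomorphic fundamental groups. Moreover, no method of distinguishing arrangements can be exhaustive, even if it runs through infinitely many invariants.

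\begin{cor}\label{cor}
Consider an algorithm which takes two arrangements over $K$ and which stops only if their topological types differ. There is an arithmetic Zariski pair over $K$, with non-isomorphic groups, on which it does not stop.

In particular, there is an arithmetic Zariski pair whose groups $G$ and $G'$ are not isomorphic, although their profinite completions are isomorphic and their lower central series quotients satisfy $G/\gamma_nG\cong G'/\gamma_nG'$ for every $n$.
\end{cor}

The proof has two parts. First, we attach arrangements to the solutions of any finite system of conditions of the form ``these two configurations of points of $\CC\PP^1$ are projectively equivalent''. We show that two such arrangements have the same topological type, or the same group, exactly when the two solutions are homotopic in a weak sense, up to complex conjugation (Theorem~\ref{class}). Second, we build a system in which a homotopy must record a complete computation of $\T$ as a finite product of commutators.

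Several ideas are borrowed. Encoding equations by incidences goes back to von Staudt and Mn\"ev~\cite{Mne}. Our way of gluing arrangements along a line is inspired by the gluing in~\cite{Ryb}. The integers $\mu_\theta$ of Section~\ref{pairs} are Milnor's triple linking numbers of three-strand braids. Counter machines were used in group theory by Kharlampovich~\cite{Kha}. Theorem~\ref{main} is an analogue of Markov's theorem on $4$-manifolds~\cite{Mar}. His method starts from an arbitrary finitely presented group, so it is not available for arrangements.

Our arrangements are large and are not real, and we do not know whether the theorem holds over $\QQ$. The question, raised again in~\cite{Gue16}, of whether the characteristic varieties of line arrangements are combinatorial is not addressed here: they agree for conjugate arrangements~\cite{Suc}.

Section~\ref{arr} defines the arrangements and states their classification. Section~\ref{pairs} deduces Theorem~\ref{main} and Corollary~\ref{cor} from it. Section~\ref{types} proves the classification, first by constructing isotopies and then by studying fundamental groups.

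\section{The arrangements}\label{arr}

\subsection{Systems of configurations}

For a finite set $I$ with $|I|\geq3$, let $\M_I$ be the space of injections $I\to\CC\PP^1$ modulo $\PGL$. An injection $J\to I$ induces a forgetful map $\M_I\to\M_J$. Homotopies of paths always fix the endpoints.

\begin{de}
A \emph{system} $\Sigma$ is a finite connected graph, with loops and multiple edges allowed, decorated as follows. Each vertex $v$ carries a finite set $I_v$. Each edge $e$, with ends $v$ and $w$, carries a set $J_e$ and injections $J_e\to I_v$ and $J_e\to I_w$. All these sets have at least four elements.

A \emph{solution} is a point $z=(z_v)\in\prod_v\M_{I_v}$ such that, for each edge $e$, the points $z_v$ and $z_w$ have the same image in $\M_{J_e}$. Two solutions $z,z'$ are \emph{homotopic} if there are paths $\gamma_v$ from $z_v$ to $z'_v$ in $\M_{I_v}$ such that, for each edge $e$, the images of $\gamma_v$ and $\gamma_w$ in $\M_{J_e}$ are homotopic.
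\end{de}

The paths $\gamma_v$ need not form a path of solutions. In particular, distinct isolated solutions can be homotopic.

We enlarge $\Sigma$ to a graph $\Sigma^+$ without loops. First subdivide each loop $e$ by a vertex carrying $J_e$. Call the vertices now present \emph{principal}. To each principal vertex $v$, attach two leaves carrying $I_v$ and, for each $i\in I_v$, one leaf carrying $I_v\setminus\{i\}$. The edge to a leaf carries the same set as the leaf, which may have only three elements. Solutions and homotopies extend to $\Sigma^+$ by restriction, so the homotopy relation does not change. We orient the edges of $\Sigma^+$ and number them $e=1,\dots,n$.

\subsection{Bridges}

Take affine coordinates $(x,y)$. Let $\ell_\infty$ be the line at infinity and let $\ell=\{y=0\}$, whose affine part we identify with $\CC$. The \emph{foot} of another line is its intersection with $\ell$.

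\begin{de}
Let $a=(a_j)_{j\in J}$ be at least three distinct points of $\CC$. A \emph{bridge} starting at $a$ is built from three \emph{centres} $P,R\in\ell_\infty$ and $Q\in\CC^2$, and from two lines $r,r'$. Put
\[
b_j=Pa_j\cap r,\qquad b'_j=Qb_j\cap r',\qquad a'_j=Rb'_j\cap\ell .
\]
The lines of the bridge are $r$, $r'$, $PQ$, $QR$, the lines $Pa_j$, $Qb_j$, $Rb'_j$, and a prescribed number of \emph{extra} lines through each centre. We require that these lines, together with $\ell$ and $\ell_\infty$, be distinct and have no incidences other than those just described. We also require that no line be vertical, and that the affine singular points of this arrangement have distinct abscissas.

These abscissas are called \emph{special}. Among them, the $a_j$ and $a'_j$ are called \emph{marked}.
\end{de}

The three perspectivities compose to a projectivity $g$ of $\ell$ with $g(a_j)=a'_j$. Let $W$ be the variety of bridges, for given $J$ and given numbers of extra lines. Let $Z$ be the variety of pairs $(a,a')$ of injections $J\to\CC$ with disjoint images and with the same class in $\M_J$. It is smooth and irreducible, of dimension $|J|+3$.

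\begin{lem}\label{bridge}\leavevmode
\begin{enumerate}
\item For every $a$ there is a bridge starting at $a$.
\item The map $W\to Z$ extends to an isomorphism, defined over $\QQ$, from $W$ onto a dense Zariski open subset of $Z\times\CC^m$ for some $m$.
\item On a non-empty fibre of $W\to Z$, no unmarked special abscissa is constant.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $P,r,Q,r',R$ and the extra lines successively in general position. Then apply a general shear $(x,y)\mapsto(x+\kappa y,y)$.

(2) If there are $k$ extra lines, then $W$ is smooth and irreducible of dimension $|J|+8+k$. Put $c=r\cap QR$ and $c_0=Pc\cap\ell$. The foot of $QR$ is $g(c_0)$, so $Q=c+t\,(g(c_0)-c)$ for some $t\in\CC$. The bridge is determined by $(a,a')$ and by $5+k$ numbers: the slope $P$, the two coefficients of $r$, the numbers $c_0$ and $t$, and the feet of the extra lines. Indeed, these give $g$, $c$, $Q$ and $R$, and then the points $b'_j=Qb_j\cap Ra'_j$ of $r'$. An injective morphism between smooth irreducible complex varieties of the same dimension is an open embedding.

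(3) Shears move the abscissas of the points outside $\ell$. The feet of $r$, of $QR$ and of the extra lines vary by the proof of~(2). Those of $r'$ and $PQ$ vary by the same argument applied to the reversed bridge.
\end{proof}

\subsection{Complex realizations}

Fix the numbers of extra lines for the edges of $\Sigma^+$ so that the $3n$ centres have pairwise distinct multiplicities, all larger than $n+5$. We write $W_e$ and $Z_e$ for the varieties attached to the edge $e$.

\begin{de}
Let $z$ be a solution of $\Sigma$. For each vertex $v$ of $\Sigma^+$, choose a representative $a_v\colon I_v\to\CC$ of $z_v$, all with disjoint images. The points of these images are the \emph{marked points}. For each edge $e$ from $v$ to $w$, choose a bridge from $a_v|_{J_e}$ to $a_w|_{J_e}$. The union of $\ell$, $\ell_\infty$ and these bridges is a \emph{model} of $z$ if its lines are distinct and if lines of different bridges meet only at double points or at marked points.
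\end{de}

All models of all solutions of $\Sigma$ have the same ordered combinatorics. A Galois or complex conjugate of a model is a model of the conjugate solution. The next two statements are proved in Section~\ref{types}.

\begin{propo}\label{models}
Every solution has models, and any two of them are ambient isotopic. If the solution is given by coordinates in a number field, then a model over that field can be computed.
\end{propo}

\begin{thm}\label{class}
Let $\A$ and $\A'$ be models of solutions $z$ and $z'$ of a system.
\begin{enumerate}
\item If $z$ is homotopic to $z'$, then $\A$ and $\A'$ are ambient isotopic.
\item If $\pi_1(E_\A)\cong\pi_1(E_{\A'})$, then $z$ is homotopic to $z'$ or to its complex conjugate $\overline{z'}$.
\end{enumerate}
Thus $\A$ and $\A'$ have the same topological type if and only if their groups are isomorphic, and this holds if and only if $z$ is homotopic to $z'$ or to $\overline{z'}$.
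\end{thm}

\section{Zariski pairs}\label{pairs}

We write $\ee(t)=\exp(2\pi it)$, and $U_k$ for the group of $k$th roots of unity. We describe a system together with a solution, and we use the points of the solution as names for the elements of the sets $I_v$.

\subsection{Symmetric vertices}

A vertex $v$ is \emph{symmetric} if it has a loop whose two injections are the identity and a permutation $\rho$ of $I_v$.

\begin{lem}\label{sym}
In a homotopy between solutions, the path at a symmetric vertex can be taken inside the fixed locus of $\rho$ in $\M_{I_v}$.
\end{lem}

\begin{proof}
The universal cover of $\M_{I_v}$ is a Teichm\"uller space. Lift $\gamma_v$ to it. Since $\rho(\gamma_v)$ is homotopic to $\gamma_v$, some lift of $\rho$ fixes both endpoints. This lift is a mapping class, hence an isometry. It therefore fixes pointwise the unique Teichm\"uller geodesic between these endpoints~\cite[Ch.~11]{FM}.
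\end{proof}

Conversely, any path in the fixed locus satisfies the condition at the loop.

The \emph{rigid vertex} is the symmetric vertex $\{0,\infty\}\cup U_{30}$, with $\rho$ the rotation by $\ee(1/30)$. Its fixed locus is finite, with one point for each primitive $30$th root of unity. So the path at this vertex is constant in any homotopy, and a solution is never homotopic to one with the complex conjugate configuration there.

To \emph{freeze} a subset of another vertex, consisting of points of $\{0,\infty\}\cup U_{30}$, is to join it by an edge to the same subset of the rigid vertex. In a homotopy, the loop traced by a frozen subset is null-homotopic.

\subsection{Triple linking numbers}

Let $x_0,x_1$ be meridians generating $\pi_1(\CC\setminus\{0,1\})$. We identify $\gamma_2F/\gamma_3F$ with $\Lambda^2H_1(F)$ for any free group $F$. A loop $\alpha$ in $\CC\setminus\{0,1\}$ with zero winding numbers then has a class $\mu(\alpha)\,x_0\wedge x_1$, with $\mu(\alpha)\in\ZZ$.

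\begin{lem}\label{dihedral}
Analytic continuation along such a loop $\alpha$ multiplies each branch of $\sqrt{1-\sqrt\lambda}$ by $(-1)^{\mu(\alpha)}$.
\end{lem}

\begin{proof}
The four branches are $\pm\sqrt{1-s}$ and $\pm\sqrt{1+s}$, where $s^2=\lambda$. The meridian $x_0$ exchanges the two pairs, and $x_1$ changes the signs in exactly one pair. So the monodromy group is dihedral of order $8$. It is nilpotent of class two, and $[x_0,x_1]$ changes all the signs.
\end{proof}

The configurations $(0,\infty,1,u,w)$ are parametrized by
\[
X=\{(u,w)\in(\CC^*)^2: u\neq1,\ w\neq1,\ u\neq w\}.
\]
The map $(a,b)\mapsto(\ee(a),\ee(b))$ is a covering $\widetilde X\to X$. Here $\widetilde X$ is the complement in $\CC^2$ of the lines $a\in\ZZ$, $b\in\ZZ$ and $b-a\in\ZZ$. The points of $\widetilde X$ above $(u,w)$ are called its \emph{labels}.

A loop $\gamma$ at $(u,w)$ is \emph{balanced} if its images under $u$, $w$ and $w/u$ are null-homotopic in $\CC\setminus\{0,1\}$. This is the condition imposed by freezing the three four-point subsets which contain $0$ and $\infty$. A balanced loop lifts to a loop $(a(t),b(t))$ at each label $\theta$, and $a$, $b$, $b-a$ have winding number zero about $0$. We set
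\[
\mu_\theta(\gamma)=\mu(b/a),\qquad\text{and}\qquad\lambda=\frac{w-1}{u-1}\colon X\to\CC\setminus\{0,1\}.
\]
Exchanging the two coordinates only changes the sign of $\mu_\theta$.

\begin{lem}\label{sum}
Let $\gamma$ be balanced. Then $\mu_\theta(\gamma)=0$ for all but finitely many labels $\theta$. The loop $\lambda\circ\gamma$ has zero winding numbers, and $\mu(\lambda\circ\gamma)=\sum_\theta\mu_\theta(\gamma)$.
\end{lem}

\begin{proof}
The map $u\colon X\to\CC\setminus\{0,1\}$ is a fibre bundle, so we may assume that $u$ is constant on $\gamma$. Lifting at a label $(a_0,b_0)$ gives a loop $b(t)$ in $\CC\setminus(\ZZ\cup(a_0+\ZZ))$. Let $\xi_j$ and $\eta_k$ be the classes of the meridians of $j$ and $a_0+k$. The loop dies when either of the two families of punctures is filled in. Hence it lies in the commutator subgroup, and its class is a finite sum $\sum c_{jk}\,\xi_j\wedge\eta_k$.

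Every label is uniquely of the form $\theta=(a_0+k-j,\,b_0-j)$. The map $b\mapsto(b-j)/(a_0+k-j)$ sends $\xi_j$ to $x_0$ and $\eta_k$ to $x_1$, and kills the other meridians. So $\mu_\theta(\gamma)=c_{jk}$. The map $b\mapsto(\ee(b)-1)/(u-1)$ sends every $\xi_j$ to $x_0$ and every $\eta_k$ to $x_1$. This gives the sum.
\end{proof}

Let $\Omega$ be a small ball about $0\in\CC^2$. If we remove from $\Omega$ some lines through $0$, the map $b/a$ identifies the commutator subgroup of its fundamental group with that of the corresponding punctured sphere. A \emph{small commutator} is a null-homologous loop in $\Omega\cap\widetilde X$ whose image under $b/a$ is the commutator of a basis of $\pi_1(\CC\setminus\{0,1\})$. By a classical lemma of Nielsen, it is unique up to free homotopy and inversion.

An \emph{elementary loop with label $\theta$} is the projection to $X$ of a loop at $\theta$ which is freely homotopic in $\widetilde X$ to a small commutator. It is balanced. Shrinking the small commutator towards $0$, where $\lambda$ is asymptotic to $b/a$, we see that
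\begin{equation}\label{odd}
\mu(\lambda\circ\beta)=\pm1\quad\text{for every elementary loop }\beta .
\end{equation}

\subsection{Doubling vertices}

A \emph{doubling vertex} is a symmetric vertex
\[
(0,\ \infty,\ 1,\ u,\ -u,\ u^2,\ w,\ u^2/w),
\]
with $\rho$ induced by the involution $\xi\mapsto u^2/\xi$. The fixed locus consists of all configurations of this shape. It is
\[
Y=\{(u,w)\in(\CC^*)^2:u^2\neq1,\ w\notin\{1,u,-u,u^2\}\}.
\]
The subsets $\{0,\infty,1,\pm u,w\}$ and $\{0,\infty,1,u^2,w\}$ give three maps $Y\to X$, namely $\pi_\pm=(\pm u,w)$ and $\pi_2=(u^2,w)$. We also use the subsets
\begin{equation}\label{frozen}
\{0,\infty,u,u^2,w\},\qquad\{0,\infty,-u,u^2,w\},\qquad\{0,\infty,1,w,u^2/w\}.
\end{equation}
They give the maps $(u,w/u)$, $(-u,-w/u)$ and $(w,u^2/w)$ from $Y$ to $X$. A loop in $Y$ is \emph{admissible} if its images under these last three maps are null-homotopic.

\begin{lem}\label{double}
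Let $(u,w)\in Y$, fix a sign $\pm$, and let $(a_0,b_0)$ be a label of $(\pm u,w)$.
\begin{enumerate}
\item If $\delta$ is an admissible loop at $(u,w)$ and $\pi_\pm\delta$ and $\pi_2\delta$ are balanced, then
\[
\mu_{(a_0,b_0)}(\pi_\pm\delta)=\mu_{(2a_0,b_0)}(\pi_2\delta).
\]
\item There is an admissible loop $\delta$ such that $\pi_\pm\delta$ is elementary with label $(a_0,b_0)$, $\pi_2\delta$ is elementary with label $(2a_0,b_0)$, and $\pi_\mp\delta$ is null-homotopic. The homotopy class of either one of the two elementary loops can be prescribed.
\end{enumerate}
\end{lem}

\begin{proof}
By the symmetry $u\mapsto-u$, we may take the sign $+$. The preimage $\widetilde Y\subset\CC^2$ of $Y$ is the complement of a locally finite family of lines. Four of them pass through $0$, namely $b/a=\infty,0,1,2$. Choose meridians of these four points of $\CC\PP^1$ with $x_\infty x_0x_1x_2=1$.

(1) Lift $\delta$ to a loop at $(a_0,b_0)$. Lift also the null-homotopies of $(u,w/u)$ and $(w,u^2/w)$. The first avoids the lines $b/a=\infty,1,2$, and the second avoids the lines $b/a=0,1,2$. So the loop $b/a$ in $\CC\PP^1\setminus\{\infty,0,1,2\}$ dies when $0$ is filled in, and also when $\infty$ is filled in. In the basis $x_\infty,x_0,x_1$, it is thus null-homologous with class $k\,x_\infty\wedge x_0$ for some $k\in\ZZ$. Filling in $2$ gives $\mu(b/a)=k$. Filling in $1$ gives $\mu(b/2a)=k$.

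(2) Let $\delta_0$ be a null-homologous loop in $\Omega\cap\widetilde Y$ whose image under $b/a$ is $[x_\infty,x_0]$. The pair $x_\infty,x_0$ becomes a basis when $1$ or $2$ is filled in. So $\delta_0$ is a small commutator both in the coordinates $(a,b)$ and in the coordinates $(2a,b)$. It dies in $\Omega$ when the line $b=0$ or the line $a=0$ is restored, so its images under $(u,w/u)$ and $(w,u^2/w)$ are null-homotopic. Each of the maps $(-u,w)$ and $(-u,-w/u)$ extends to the complement of a single line in $\Omega$, so these images are null-homotopic too.

The prescribed elementary loop is obtained by conjugating $\delta_0^{\pm1}$ by a path. In the relevant coordinates this path starts at $(a_0,b_0)$, and a small perturbation moves it into $\widetilde Y$. The resulting loop projects to the required $\delta$.
\end{proof}

\subsection{Counter machines}

A two-counter machine has finitely many states, an initial state $q_0$, and two counters with values in $\ZZ_{\geq0}$. Each state is either halting or carries one instruction, of one of the following types:
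\begin{itemize}
\item add $1$ to counter $i$ and go to $q'$;
\item if counter $i$ is zero go to $q'$, otherwise subtract $1$ from it and go to $q''$.
\end{itemize}
A \emph{position} is a state together with the values of the counters. Call the machine \emph{tidy} if its run from $(q_0,0,0)$ either visits infinitely many positions, or halts at a position which is reached from only finitely many positions.

\begin{lem}\label{tidy}
From any machine $\T$ one can compute a tidy machine which halts on empty counters if and only if $\T$ does.
\end{lem}

\begin{proof}
We add a clock to Minsky's encoding. Represent the counters $(m_1,m_2)$ of $\T$ at time $t$ by $x=2^{m_1}3^{m_2}5^t$. A step of $\T$ multiplies $x$ by a factor $c_1/c_2\in\{5,10,15,5/2,5/3\}$. This factor and the next state depend only on the current state and on $x\bmod6$.

The new machine sets its first counter to $1$, and then performs one round for each step of $\T$. A round consists of two loops. The first moves counter $1$ into counter $2$, recording the residue modulo $6$ in the state. The second repeatedly removes $c_2$ from counter $2$ and adds $c_1$ to counter $1$, until counter $2$ is zero. If a removal cannot be completed, the machine stops in a separate state; this never happens in the run from empty counters.

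If $\T$ does not halt, then $x$ tends to infinity. Suppose that $\T$ halts, and that there is an infinite backward run from the final position. It cannot remain in one loop, because each loop run backwards decreases a counter. So it passes through infinitely many ends of rounds. At each of them counter $2$ is zero, and from one to the next counter $1$ is multiplied by at least $5/3$. This gives an infinite decreasing sequence of positive integers, which is absurd. Each position has finitely many immediate predecessors, so K\"onig's lemma shows that the machine is tidy.
\end{proof}

From now on $\T$ is tidy. We let it act on \emph{triples} $c=(q,k,l)$, with $k\in\ZZ\setminus3\ZZ$ and $l\in\ZZ\setminus5\ZZ$, by reading the $2$-adic valuations of $k$ and $l$ as the counters. Thus adding $1$ is doubling, subtracting $1$ is halving, and the zero test is a parity test. We write $c^+$ for the successor of $c$, and we put
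\[
v(c)=\bigl(q,\ee(k/6),\ee(l/10)\bigr),\qquad\theta(c)=(k/6,l/10).
\]
A counter is zero exactly when the corresponding root of unity has even order.

\subsection{The system of a machine}

Put $u_0=\ee(1/6)$, $w_0=\ee(1/10)$ and $\lambda_0=(w_0-1)/(u_0-1)$. Fix $s$ and $\tau$ with $s^2=\lambda_0$ and $\tau^2=1-s$. Let $K_0=\QQ(\ee(1/30))$ and $K=K_0(\tau)$.

\begin{lem}
The field $K$ has degree $32$, and it has an involution $\sigma$ which fixes $K_0(s)$ and sends $\tau$ to $-\tau$.
\end{lem}

\begin{proof}
With $\varphi=(1+\sqrt5)/2$, we have
\[
\lambda_0=-\ee(7/15)/\varphi,\qquad1-\lambda_0=2\sin(\pi/15)\,\ee(1/20).
\]
The number $\ee(7/15)$ is a square in $K_0$. The field $\QQ(\sqrt{-\varphi})$ is not Galois, so it is not contained in $K_0$. Hence $s\notin K_0$. If $1-s$ were a square in $K_0(s)$, its norm $1-\lambda_0$ would equal $\eta^2$ for some $\eta\in K_0$. Then $\eta/\bar\eta=\pm\ee(1/20)$ would lie in $K_0$, which is false.
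\end{proof}

We now define a system $\Sigma_\T$ and a solution $z$ over $K$. Its vertices and edges are the following.

\begin{enumerate}
\item[(a)] The rigid vertex.

\item[(b)] A \emph{state vertex} $(q,u,w)$ for each state $q$, each $u\in U_6\setminus\{\pm1\}$ and each $w\in U_{10}\setminus\{\pm1\}$. Its configuration is $(0,\infty,1,u,w)$, and the three four-point subsets containing $0$ and $\infty$ are frozen. The map $c\mapsto(v(c),\theta(c))$ is a bijection from triples to state vertices equipped with a label.

\item[(c)] A doubling vertex at $(u,w)$, with the subsets~\eqref{frozen} frozen, for each state $q$ whose instruction concerns counter $1$, each $u\in U_6\setminus\{\pm1\}$ of odd order, and each $w\in U_{10}\setminus\{\pm1\}$.

If the instruction is an addition, edges join the subsets $\pi_\pm$ to $(q,\pm u,w)$ and the subset $\pi_2$ to $(q',u^2,w)$.

If it is a test, edges join $\pi_2$ to $(q,u^2,w)$ and $\pi_\pm$ to $(q'',\pm u,w)$. In this case a \emph{direct edge} also joins $(q,-u,w)$ to $(q',-u,w)$ by the identity.

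Instructions on counter $2$ are treated in the same way, with the two coordinates exchanged.

\item[(d)] Two symmetric vertices $(0,\infty,1,s,-s,s^2)$ and $(0,\infty,1,\tau,-\tau,\tau^2)$, with the involutions $\xi\mapsto s^2/\xi$ and $\xi\mapsto\tau^2/\xi$. Their fixed loci are the curves $s\in\CC\setminus\{0,\pm1\}$ and $\tau\in\CC\setminus\{0,\pm1\}$. One edge joins the subset $(\infty,1,u_0,w_0)$ of the vertex $v_0=(q_0,u_0,w_0)$ to $(\infty,0,1,s^2)$. Another joins $(\infty,1,0,s)$ to $(\infty,0,1,\tau^2)$. On the fixed loci, these edges express $\lambda=s^2$ and $1-s=\tau^2$.
\end{enumerate}

The conjugate solution $z^\sigma$ differs from $z$ only at the last vertex, where $\tau$ is replaced by $-\tau$.

\begin{propo}\label{halt}
If $\T$ halts, then $z$ is homotopic to $z^\sigma$. Otherwise $z$ is homotopic neither to $z^\sigma$ nor to $\overline{z^\sigma}$.
\end{propo}

\begin{proof}
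The rigid vertex rules out a homotopy from $z$ to $\overline{z^\sigma}$.

Suppose that $\T$ does not halt and that $(\gamma_v)$ is a homotopy from $z$ to $z^\sigma$. By Lemma~\ref{sym}, the paths at symmetric vertices can be taken in the fixed loci. The paths at the state vertices are balanced loops, and those at the doubling vertices are admissible loops. Put
\[
m(c)=\mu_{\theta(c)}(\gamma_{v(c)}).
\]
By Lemma~\ref{sum}, the function $m$ has finite support. By Lemma~\ref{double}(1) and the direct edges, $m(c^+)=m(c)$ whenever $c^+$ exists. A triple with $v(c)=v_0$ has state $q_0$ and empty counters, so its run visits infinitely many triples. Hence $m(c)=0$ for all such $c$. Lemma~\ref{sum} now gives $\mu(\lambda\circ\gamma_{v_0})=0$. By the edges in~(d), the path at the last vertex ends at the continuation of $\sqrt{1-\sqrt\lambda}$ along $\lambda\circ\gamma_{v_0}$. By Lemma~\ref{dihedral} it ends at $\tau$ rather than at $-\tau$, a contradiction.

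Suppose now that $\T$ halts. Let $\mathcal T$ be the set of triples whose run reaches the last triple of the run of $c_0=(q_0,1,1)$. The odd parts of $k$ and $l$ never change, so these triples have the form $(q,2^{m_1},2^{m_2})$. Since $\T$ is tidy, $\mathcal T$ is a finite tree, rooted at that last triple. Order $\mathcal T$ first by distance to the root, then by the order of the successors, breaking ties arbitrarily. For triples other than the root, $c<d$ then implies $c^+\leq d^+$.

Starting from the root, we choose for each $c\in\mathcal T$ an elementary loop $\beta_c$ at $v(c)$ with label $\theta(c)$. The choice at the root is arbitrary. If the step $c\to c^+$ uses a direct edge, put $\beta_c=\beta_{c^+}$. Otherwise it uses a doubling vertex. Lemma~\ref{double}(2) then gives an admissible loop $\delta_c$ whose three projections are $\beta_{c^+}$, an elementary loop $\beta_c$ with label $\theta(c)$, and a trivial loop.

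At a state vertex $v$, let $\gamma_v$ be the product of the $\beta_c$ with $v(c)=v$. At a doubling vertex, take the product of the loops $\delta_c$ defined there. All products follow the order of $\mathcal T$. At the rigid vertex take the constant path. The conditions at the frozen subsets hold, because the $\beta_c$ are balanced and the $\delta_c$ are admissible.

Consider an edge between a doubling vertex and a state vertex $v$. The steps $c\to c^+$ of $\mathcal T$ which use this edge correspond bijectively to the triples of $\mathcal T$ at $v$. The bijection is $c\mapsto c$ if they leave $v$ along this edge, and $c\mapsto c^+$ if they arrive at $v$ along it. In the second case we use that every triple at $v$ has exactly one predecessor through this edge, and that $\mathcal T$ is closed under taking predecessors. Both bijections preserve the order, and the remaining factors $\delta_c$ project trivially. So the condition at this edge holds. The same argument applies to the direct edges.

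Finally, $c_0$ is the only triple of $\mathcal T$ at $v_0$, so $\gamma_{v_0}=\beta_{c_0}$. At the vertices in~(d), take the continuations of $s=\sqrt\lambda$ and $\tau=\sqrt{1-s}$ along $\lambda\circ\beta_{c_0}$. The first is closed. The second ends at $-\tau$, by~\eqref{odd} and Lemma~\ref{dihedral}. This is a homotopy from $z$ to $z^\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Make $\T$ tidy by Lemma~\ref{tidy}, and compute a model $\A_\T$ of $z$ over $K$ by Proposition~\ref{models}. Then $\A_\T^\sigma$ is a model of $z^\sigma$. Apply Proposition~\ref{halt} and Theorem~\ref{class}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The algorithm does not stop on $(\A_\T,\A_\T^\sigma)$ when $\T$ halts. If it stopped whenever $\T$ does not halt, then running it in parallel with $\T$ would solve the halting problem. This proves the first assertion.

For the second, use the algorithm which computes presentations of the two groups and searches for an $n$ such that their quotients by $\gamma_n$ are not isomorphic. Each comparison is effective, since the isomorphism problem for finitely generated nilpotent groups is solvable~\cite{GS}. The profinite completions are the \'etale fundamental groups of conjugate varieties, so they are isomorphic.
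\end{proof}

\section{Topological types}\label{types}

\subsection{Construction of isotopies}

We flatten the bridges towards $\ell$ at very different scales. They can then be deformed along $\ell$ independently of each other.

\begin{lem}\label{flat}
Let $a(t)$, $t\in[0,1]$, be a smooth path of injections $\coprod_vI_v\to\CC$. For each edge $e$, let $B_e(t)$ be a smooth path in $W_e$, and let $\psi_{e,t}$ be a smooth family of diffeomorphisms of $\CC$ supported in a fixed compact set. Assume that for all $t$:
\begin{enumerate}
\item[(i)] $\psi_{e,t}$ sends the marked abscissas of $B_e(t)$ to the corresponding points of $a(t)$;
\item[(ii)] the images of the unmarked special abscissas of all the bridges are distinct from each other and from the points of $a(t)$.
\end{enumerate}
Transform the lines of $B_e(t)$ by $(x,y)\mapsto(\psi_{e,t}(x),\varepsilon^ey)$ and take closures in $\CC\PP^2$. If $\varepsilon>0$ is small, these curves, together with $\ell$ and $\ell_\infty$, form a smooth family of embedded spheres. Any two of them meet once and transversally, and their combinatorics is that of a model.
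\end{lem}

\begin{proof}
All estimates are uniform in $t$. Each curve is a graph $y=\varepsilon^eh(\psi_{e,t}^{-1}(x))$, with $h$ a non-constant affine function. It is a straight line for large $|x|$, so its closure is a smooth sphere. The curves of one bridge meet each other, $\ell$ and $\ell_\infty$ as the original lines do. In particular, no two of them meet on $\ell$.

Take curves $C$ and $C'$ from bridges $e<f$. Their slopes at infinity differ for small $\varepsilon$. In the global coordinate $\xi=h(\psi_{e,t}^{-1}(x))$ given by $C$, their affine intersections are the solutions of an equation
\[
\xi=\varepsilon^{f-e}H_t(\xi),
\]
where $H_t$ has bounded derivative and $H_t(0)$ is bounded. By the contraction principle there is exactly one solution, and the intersection is transverse. Its abscissa tends to the foot of $C$ as $\varepsilon\to0$.

It remains to examine an affine point $p$ lying on three curves $C_1,C_2,C_3$, from bridges $e_1\leq e_2\leq e_3$ with $e_1<e_3$. We allow $C_3=\ell$, with $e_3=\infty$.

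If $e_1=e_2$, then $p$ has bounded abscissa and its height has exact order $\varepsilon^{e_1}$. So it cannot lie on $C_3$. Hence $e_1<e_2$, and the abscissa of $p$ is close to the foot of $C_1$. If $e_2=e_3$, this abscissa is also the image of an unmarked special abscissa of the bridge $e_2$, contrary to~(ii). So $e_2<e_3$, and the abscissa is close to the foot of $C_2$ as well. By~(i) and~(ii), these two feet are the same point of $a(t)$. As $C_1$ and $C_2$ meet only once, $p$ is this point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{models}]
Fix a representative of each $z_v$. By Lemma~\ref{bridge}(2), the models of $z$ are parametrized by a Zariski open subset of $\prod_v\PGL\times\prod_e\CC^{m_e}$.

The graph $\Sigma^+$ has no loops. So, by Lemma~\ref{bridge}(1) and~(2), every edge admits a bridge when the $a_v$ are in general position. By Lemma~\ref{bridge}(3), the bridges can be chosen to satisfy~(ii) with all $\psi_{e,t}$ equal to the identity. Lemma~\ref{flat}, applied to these constant data, produces a model.

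The parameter space is therefore non-empty and connected, and all models of $z$ are ambient isotopic by~\cite{Ran}. The parameter space also has points with rational coordinates. One finds such a point by enumeration, testing the incidences each time. It gives a model over the field of the chosen representatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}(1)]
Let $(\gamma_v)$ be a homotopy from $z$ to $z'$ on $\Sigma^+$. Write $\Conf_I$ for the space of injections $I\to\CC$. The map $\Conf_I\to\M_I$ is a fibration with connected fibres. Lift each $\gamma_v$ to a path $a_v(t)$ in $\Conf_{I_v}$.

For an edge $e$ from $v$ to $w$, put
\[
\alpha_e(t)=\bigl(a_v(t)|_{J_e},\,a_w(t)|_{J_e}\bigr).
\]
By homotopy lifting, $\alpha_e$ is homotopic in $\Conf_{J_e}\times\Conf_{J_e}$ to a path of pairs with the same class in $\M_{J_e}$. These finitely many paths and homotopies take place in a bounded disc. Translate the data belonging to different vertices far away from each other. The paths $a_v(t)$ then form a path $a(t)$ of distinct points, and $\alpha_e$ is homotopic in $\Conf_{J_e\sqcup J_e}$ to a path in $Z_e$.

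Prolong each $a_v$ slightly at both ends by projectivities, so that $a(0)$ and $a(1)$ are in general position. As in the previous proof, there are bridges $B_e(0)$ and $B_e(1)$ over them which satisfy~(ii). The complement of $W_e$ in $Z_e\times\CC^{m_e}$ has real codimension at least two. So these bridges are joined by a path $B_e(t)$ in $W_e$ whose marked abscissas trace a path homotopic to $\alpha_e$.

Let $c_e(t)$ be the configuration of all special abscissas of $B_e(t)$. Forgetting the unmarked ones is a fibration. Hence $c_e$ is homotopic to a path $\tilde c_e$ whose marked part is exactly $\alpha_e$. Collisions have real codimension two, so we can perturb the unmarked parts of the $\tilde c_e$, keeping the endpoints fixed, until they avoid each other and the points of $a(t)$. We take all paths and homotopies to be smooth. Isotopy extension with the parameter $t$, applied to the homotopy from $c_e$ to $\tilde c_e$, gives compactly supported diffeomorphisms with
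\[
\psi_{e,t}(c_e(t))=\tilde c_e(t),\qquad\psi_{e,0}=\psi_{e,1}=\mathrm{id}.
\]

Lemma~\ref{flat} now gives a smooth family of arrangements of spheres with constant combinatorics, which starts at a model of $z$ and ends at a model of $z'$. Stratify $\CC\PP^2\times[0,1]$ by the traces of the spheres and of their intersection points. This is a Whitney stratification, since the closure of each stratum is a smooth submanifold. The projection to $[0,1]$ is a proper stratified submersion. Thom's first isotopy lemma~\cite{Mat} provides an ambient isotopy between the two models. We conclude by Proposition~\ref{models}.
\end{proof}

\subsection{Fundamental groups}

Let $\Phi\colon G\to G'$ be any isomorphism between $G=\pi_1(E_\A)$ and $G'=\pi_1(E_{\A'})$. In this subsection, primes refer to $\A'$, except in the notation $r'$ for the second axis of a bridge. For a centre $p$, let $S_p$ be the pencil of lines through $p$ with the lines of $\A$ removed. Put $F_p=\pi_1(S_p)$. Projection from $p$ induces a surjection $f_p\colon G\to F_p$.

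\begin{lem}\label{pencil}
For every centre $p$ we have $\Phi(\ker f_p)=\ker f'_p$. So $\Phi$ induces an isomorphism $\Phi_p\colon F_p\to F'_p$.
\end{lem}

\begin{proof}
The first resonance variety of $\A$ in $H^1(G;\CC)$ depends only on $G$. Each point $p$ of multiplicity $m\geq3$ contributes a local component $f_p^*H^1(F_p;\CC)$, of dimension $m-1$. All the other components have dimension at most $4$, by~\cite{FY} and~\cite[Section~5]{PY}. The multiplicity of a centre is at least $6$ and is shared by no other point. Hence $\Phi^*$ matches the local components of $p$ in the two arrangements.

The group $\ker f_p$ is finitely generated. Indeed, $E_\A\to S_p$ becomes a bundle with connected fibre once finitely many fibres are removed. The meridians of these fibres map to the meridians of the removed points, and they are trivial in $G$. So $\ker f_p$ is the image of the fundamental group of a general fibre.

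Thus $f'_p\Phi(\ker f_p)$ is a finitely generated normal subgroup of the free group $F'_p$, and so it is trivial or of finite index. Every class in $H^1(F'_p;\CC)$ vanishes on it, so it is trivial. The same argument applies to $\Phi^{-1}$.
\end{proof}

Let $p$ and $q$ be centres such that the line $pq$ belongs to $\A$. For a line $L\in\A$ containing neither of them, let $T(L)$ be the set of points of $L$ which lie both on a line of $\A$ through $p$ and on a line of $\A$ through $q$. The projections from $p$ and $q$ onto $L$ make $\pi_1(L\setminus T(L))$ a quotient of $F_p$ and of $F_q$.

\begin{lem}\label{persp}
Assume that $|T(L_0)|\geq3$ for one such line $L_0$, and that $|T(L)|\leq2$ for all the others. Put $F=\pi_1(L_0\setminus T(L_0))$. Then $\Phi_p$ and $\Phi_q$ descend to isomorphisms $F\to F'$ which differ by an inner automorphism.
\end{lem}

\begin{proof}
The complement of the lines of $\A$ through $p$ or $q$ is $S_p\times S_q$. So $G\to F_p\times F_q$ is onto, and its kernel $N$ is normally generated by meridians $m_L$ of the remaining lines. By Lemma~\ref{pencil}, $\Phi(N)=N'$.

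A tubular neighbourhood of the smooth part of $\A$ in $L$ gives a subgroup of $G$ which commutes with $m_L$. Its image $\Gamma_L$ in $F_p\times F_q$ is the image of the fundamental group of $L\cap(S_p\times S_q)$. By Goursat's lemma, $\Gamma_L$ is conjugate to the fibre product of $F_p$ and $F_q$ over $\pi_1(L\setminus T(L))$. For $L\neq L_0$ the latter group is abelian, so $\Gamma_L$ contains $[F_p,F_p]\times1$.

Put $S'=L'_0\setminus T(L'_0)$, and let $\mathbb H$ be its universal cover, a disc. The two projections map $E_{\A'}$ into the complement of the diagonal in $S'\times S'$. A loop in $N'$ thus lifts to a loop in $\mathbb H\times\mathbb H$ which avoids the graphs of all the deck transformations. Its linking numbers with these graphs define a homomorphism
\[
\lk\colon N'\to\ZZ[F'].
\]
Only finitely many of them are non-zero, because $F'$ acts properly. The map $\lk$ is non-zero on a meridian of $L'_0$. It is equivariant for conjugation on $N'$ and for the action $(x,y)\cdot g=\bar xg\bar y^{-1}$ of $F'_p\times F'_q$ on $F'$, where bars denote images in $F'$.

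Consequently $\lk(\Phi(m_L))\neq0$ for some $L$. The support of this element is a non-empty finite subset of $F'$ which is invariant under $(\Phi_p\times\Phi_q)(\Gamma_L)$. If $L\neq L_0$, it is invariant under left multiplication by the infinite group $[F',F']$, which is impossible. So $L=L_0$.

The group $\Gamma_{L_0}$ contains $\ker(F_p\to F)\times1$. Hence the image of $\Phi_p(\ker(F_p\to F))$ in $F'$ is finite, and so trivial. The same holds for $q$ and for $\Phi^{-1}$. Therefore $\Phi_p$ and $\Phi_q$ descend to isomorphisms $\phi_p,\phi_q\colon F\to F'$.

Finally, the image of $\Gamma_{L_0}$ in $F\times F$ is conjugate to the diagonal. The existence of a finite orbit gives $g\in F'$ such that $\phi_p(x)=g\phi_q(x)g^{-1}$ for all $x$ in a subgroup of finite index. Roots are unique in free groups, so this holds for all $x\in F$.
\end{proof}

In a model, Lemma~\ref{persp} applies in the following two situations.
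\begin{enumerate}
\item[(A)] The centres are $P,Q$ in one bridge, and $L_0=r$. Then $T(r)$ consists of the $b_j$ and $r\cap PQ$. For any other $L$, the set $T(L)$ is contained in $\{L\cap PQ,\,R\}$. The centres $Q,R$ with $L_0=r'$ are symmetric to this case.
\item[(B)] The centres lie on $\ell_\infty$, belong to different bridges, and their lines have at least three marked feet in common. Then $L_0=\ell$, and $T(\ell)$ consists of these feet and $\infty$. For any other $L$, the set $T(L)$ consists of $L\cap\ell_\infty$ and at most one marked point.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{class}(2)]
We consider isomorphisms up to inner automorphisms. Let $v$ be a principal vertex and $e$ an edge at $v$. Up to reversing the bridge of $e$, its centre on the side of $v$ is $P$. Choose an edge different from $e$ which joins $v$ to a leaf carrying $I_v$, and let $p$ be the centre of its bridge on the side of $v$.

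By~(B) applied to $P$ and $p$, the map $\Phi_P$ preserves the kernel obtained by filling in all punctures of $S_P$ except the lines $Pa_j$ and $\ell_\infty$. By~(A), it preserves the kernel obtained by filling in all punctures except the lines $Pa_j$ and $PQ$. It therefore preserves the product of these kernels. So it descends to an isomorphism
\[
\Phi_e\colon\pi_1(\CC\PP^1\setminus z_v(J_e))\longrightarrow\pi_1(\CC\PP^1\setminus z'_v(J_e)).
\]
By Lemma~\ref{persp}, the maps $\Phi_Q$, $\Phi_R$ and $\Phi_p$ descend to this same $\Phi_e$. In particular, $\Phi_e$ does not depend on the end of $e$ which is used.

The two leaves carrying $I_v$ thus define one isomorphism
\[
\Phi_v\colon\pi_1(\CC\PP^1\setminus z_v(I_v))\longrightarrow\pi_1(\CC\PP^1\setminus z'_v(I_v)),
\]
and $\Phi_v$ descends to $\Phi_e$ for every edge $e$ at $v$. The leaf carrying $I_v\setminus\{i\}$ shows that $\Phi_v$ matches the normal closures of the meridians of $i$. By a theorem of Magnus, two elements of a free group with the same normal closure are conjugate up to inversion~\cite[Prop.~II.5.8]{LS}. So $\Phi_v$ sends the meridian of each $i$ to a conjugate of the meridian of $i$ or of its inverse.

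By the Dehn--Nielsen--Baer theorem~\cite[Thm.~8.8]{FM}, $\Phi_v$ is induced by a homeomorphism $h_v\colon(\CC\PP^1,z_v)\to(\CC\PP^1,z'_v)$ which respects the indices. For an edge $e$ between principal vertices $v$ and $w$, both $h_v$ and $h_w$ induce $\Phi_e$. By the same theorem, they are isotopic relative to $J_e$. Since the graph is connected, the $h_v$ all preserve the orientation or all reverse it. In the second case we compose them with complex conjugation and replace $z'$ by $\overline{z'}$.

Isotopy classes of orientation-preserving homeomorphisms $(\CC\PP^1,z_v)\to(\CC\PP^1,z'_v)$ which respect the indices correspond bijectively to homotopy classes of paths from $z_v$ to $z'_v$ in $\M_{I_v}$. This correspondence commutes with forgetful maps. The $h_v$ therefore define the required homotopy of solutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Art} E.~Artal Bartolo, \emph{Sur les couples de Zariski}, J. Algebraic Geom. \textbf{3} (1994).

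\bibitem{ACCM} E.~Artal Bartolo, J.~Carmona Ruber, J.~I.~Cogolludo-Agust\'in and M.~Marco Buzun\'ariz, \emph{Topology and combinatorics of real line arrangements}, Compos. Math. \textbf{141} (2005).

\bibitem{ACGM} E.~Artal Bartolo, J.~I.~Cogolludo-Agust\'in, B.~Guerville-Ball\'e and M.~Marco Buzun\'ariz, \emph{An arithmetic Zariski pair of line arrangements with non-isomorphic fundamental group}, RACSAM \textbf{111} (2017).

\bibitem{AFG} E.~Artal Bartolo, V.~Florens and B.~Guerville-Ball\'e, \emph{A topological invariant of line arrangements}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

\bibitem{FY} M.~Falk and S.~Yuzvinsky, \emph{Multinets, resonance varieties, and pencils of plane curves}, Compos. Math. \textbf{143} (2007).

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{GS} F.~Grunewald and D.~Segal, \emph{Some general algorithms. II: Nilpotent groups}, Ann. of Math. \textbf{112} (1980).

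\bibitem{Gue16} B.~Guerville-Ball\'e, \emph{An arithmetic Zariski 4-tuple of twelve lines}, Geom. Topol. \textbf{20} (2016).

\bibitem{Gue22} B.~Guerville-Ball\'e, \emph{The loop-linking number of line arrangements}, Math. Z. \textbf{301} (2022).

\bibitem{Gue26} B.~Guerville-Ball\'e, \emph{LA-MOKA: a combinatorial discretization algorithm for the braid monodromy of line arrangements}, arXiv:2607.29333.

\bibitem{Kha} O.~Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981).

\bibitem{LS} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{Mar} A.~A.~Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR \textbf{121} (1958).

\bibitem{Mat} J.~Mather, \emph{Notes on topological stability}, Bull. Amer. Math. Soc. \textbf{49} (2012).

\bibitem{Min} M.~Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

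\bibitem{Mne} N.~E.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer, 1988.

\bibitem{PY} J.~V.~Pereira and S.~Yuzvinsky, \emph{Completely reducible hypersurfaces in a pencil}, Adv. Math. \textbf{219} (2008).

\bibitem{Ran} R.~Randell, \emph{Lattice-isotopic arrangements are topologically isomorphic}, Proc. Amer. Math. Soc. \textbf{107} (1989).

\bibitem{Rod} A.~Rodau, \emph{Homology inclusion of complex line arrangements}, arXiv:2501.10558.

\bibitem{Ryb} G.~Rybnikov, \emph{On the fundamental group of the complement of a complex hyperplane arrangement}, Funct. Anal. Appl. \textbf{45} (2011).

\bibitem{Suc} A.~I.~Suciu, \emph{Profinite completions and cohomology jump loci}, arXiv:2609.38675.

\bibitem{Zar} O.~Zariski, \emph{On the problem of existence of algebraic functions of two variables possessing a given branch curve}, Amer. J. Math. \textbf{51} (1929).

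\end{thebibliography}

\end{document}
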